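\documentclass[11pt,a4paper,leqno]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\setlist[enumerate,1]{label=(\alph*),ref=(\alph*)}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{miniremark}[theorem]{}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\HM}{\mathscr{H}}
\newcommand{\LM}{\mathscr{L}}
\newcommand{\cnt}{\mathscr{C}}
\newcommand{\Per}{\mathbf{P}}
\newcommand{\oball}[2]{\mathbf{U}(#1,#2)}
\newcommand{\cball}[2]{\mathbf{B}(#1,#2)}
\newcommand{\side}[1]{\mathbf{l}(#1)}
\newcommand{\sph}[1]{\langle #1\rangle}
\newcommand{\without}{\mathbin{\sim}}
\newcommand{\restrict}{\mathbin{\llcorner}}
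\DeclareMathOperator{\Bdry}{Bdry}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Clos}{Clos}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Tan}{Tan}
\DeclareMathOperator{\lk}{lk}

\title{Existence of minimisers in deformation classes\\ for a geometric elliptic variational problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fang and Kolasi\'nski proved that an elliptic functional attains its minimum in every class of $m$~dimensional subsets of~$\R^n$ which is closed under deformations and under local Hausdorff limits. We determine when closure under limits can be dropped. Let $2 \le m < n$, let the boundary be a compact neighbourhood retract, and consider classes of compact sets which are closed merely under continuous maps fixing the boundary. If $m = n-1 \ge 3$, every such class contains a minimiser. For all other $m$ and~$n$ this fails, even for the area. For the area in co-dimension one we also obtain Lipschitz deformations. This solves David's sliding Plateau problem for hypersurfaces of~$\R^n$, $n \ge 4$, in three cases: free boundaries, boundaries lying on a convex hypersurface, and arbitrary smooth boundaries spanned by a connected oriented hypersurface. Along the way we show that every smooth closed oriented submanifold of co-dimension two bounds a size minimising integral current.
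\end{abstract}

\tableofcontents

\section{Introduction}

In the set theoretic Plateau problem one is given a boundary $B \subseteq \R^n$, a class~$\mathcal C$ of competitors, and an integrand~$F$ depending on a point and an $m$-plane. One asks for $S \in \mathcal C$ for which the integral $\Phi_F(S \without B)$ is least. Building on Almgren's work~\cite{Alm68}, Fang and Kolasi\'nski~\cite[3.20]{FK18} proved that such a set exists if $F$ is bounded and elliptic and $\mathcal C$ is a \emph{good class}, i.e., is closed under certain deformations and under local Hausdorff limits. Theorems of the same kind, with other hypotheses on $F$ and~$B$, are due to Harrison and Pugh~\cite{HP17}, De~Philippis, De~Rosa, and Ghiraldin~\cite{DDG20}, De~Rosa and Kolasi\'nski~\cite{DK20}, and Labourie~\cite{Lab21}. They either require some closure under limits or produce a limit set without asserting that it is a competitor.

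Closure under limits holds for classes defined by \v{C}ech homology or by linking. It fails for the classes which come from parametrisations: the images of a fixed disc, the sets in which a cycle bounds in singular homology, and the \emph{sliding deformations} of a fixed set proposed by David~\cite{Dav14}. The difficulty with sliding classes is already noted in the introduction of~\cite{FK18}. They are known to contain minimisers in some cases with $m = 2$. Fang~\cite{Fan16} treated sets in~$\R^3$ containing a smooth boundary surface. David and Labourie~\cite{DL25} treated curves with good access to the complement of their convex hull, e.g., curves on a convex surface in~$\R^3$. These proofs retract a neighbourhood onto the limit set, so they rest on the regularity theory of two dimensional minimal sets (for its present state at the boundary see also De~Lellis and Glaudo~\cite{DG26}). As David explains in~\cite{Dav18}, no such retraction is known for $m \ge 3$, and we know of no earlier existence theorem for sliding classes in these dimensions.

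Our main theorem~\ref{thm:main} says that for $m = n-1 \ge 3$ no closure under limits is needed. It suffices that $\mathcal C$ be closed under continuous maps fixing~$B$, where $B$ is any compact neighbourhood retract. Ellipticity may also be weakened to convexity. The range of dimensions is optimal: for every other pair $2 \le m < n$ the statement is false; see~\ref{thm:example}. For the area we prove in~\ref{thm:lip} that closure under Lipschitz maps suffices for three kinds of boundaries, which gives solutions to David's problem as he posed it; see~\ref{cor:sliding}. One of the estimates also yields size minimising integral currents of co-dimension one with arbitrary smooth boundary of multiplicity one; see~\ref{thm:size}. Morgan~\cite{Mor89} proved this for boundaries lying on the boundary of their convex hull; see~\cite{DH03} for the general problem. What is left open is listed in~\ref{rem:open}.

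We do not construct a retraction. We first find a minimal set~$E$ as the jump set of a section of an abelian covering space of $\R^n \without B$. Then we map a competitor into the union of $E$, $B$, and an $\HM^m$~null set by a construction with infinitely many scales, which requires no knowledge of the topology of~$E$. This construction, theorem~\ref{thm:fill}, is the main new tool. The second new ingredient is the multiplicity bound~\ref{lem:hardy}, which relies on the size of the constant in Hardy's inequality around a submanifold of co-dimension two.

Several ideas are borrowed. White~\cite{Whi83} discovered that for $m \ge 3$ the Hurewicz theorem turns chains into maps at no cost in area; he thus obtained least area maps when the minimising current is regular enough. Lipschitz maps built on nested families of small cubes go back to Kaufman~\cite{Kau79} and were combined with homotopy theory by Wenger and Young~\cite{WY14}. Covering spaces were used for soap films by Brakke~\cite{Bra95} and Amato, Bellettini, and Paolini~\cite{ABP17}; see also \cite{Cho89,BMS25,Tis26}. Section~\ref{sec:part} adapts known arguments of Congedo, Massari, and Tamanini~\cite{CT91,MT93}. The example in section~\ref{sec:example} is modelled on Fleming's curve which requires infinite genus~\cite{Fle56}.

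\section{Notation}

We mostly follow~\cite{Fed69} and~\cite{FK18}. Thus $A \without B$ is the difference of sets, $f[A]$ is the image of~$A$, $\oball ar$ and $\cball ar$ are open and closed balls, and $I = [0,1]$. We write $|x|_\infty$ for the maximum norm and $\Per(W)$ for the perimeter of~$W$. The letter~$C$ denotes constants which may change from line to line.

Cubes are closed. The side length of a cube~$q$ is~$\side q$, and $kq$ is the concentric cube with side $k\side q$. Cubical chains are identified with their subdivisions, and $a \restrict A$ is the part of the chain~$a$ formed by the cells whose relative interiors lie in~$A$. Polyhedra are compact. They are Lipschitz neighbourhood retracts, so a continuous map between polyhedra can be made Lipschitz by a homotopy which fixes any subpolyhedron on which it is already Lipschitz.

Homology is singular, with integer coefficients unless stated otherwise, and $\check H^*$ is \v{C}ech cohomology. For $n \ge 3$, compact $A \subseteq \R^n$, and an abelian group~$\Pi$, Alexander duality reads
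\begin{equation}\label{eq:alex}
\check H^{n-2}(A;\Pi) \simeq H_1(\R^n \without A) \otimes \Pi \,.
\end{equation}
It is natural with respect to inclusions and is given by linking numbers; see~\cite[Chapter~6]{Spa66}.

\section{Statement of the main results}

Throughout, $B \subseteq \R^n$ is a non-empty compact set which is a retract of one of its neighbourhoods, and $U = \R^n \without B$.

\begin{definition}[{cf.~\cite[3.6, 3.13]{FK18}}]
A \emph{bounded integrand} is a continuous function $F$ on $\R^n \times \mathbf G(n,m)$ with $0 < \inf F \le \sup F < \infty$. If $S$ is measurable and $\HM^m(S) < \infty$, then $\Phi_F(S)$ is the $\HM^m$~integral of $F(x,\Tan^m(S,x))$ over the rectifiable part of~$S$ plus the integral of the mean value of $F(x,\cdot)$ over the purely unrectifiable part. Otherwise $\Phi_F(S) = \infty$. If $m = n-1$, we call $F$ \emph{convex} if $\phi_x(\nu) = |\nu| F(x,\nu^\perp)$ is a convex function of $\nu \in \R^n$ for each~$x$.
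\end{definition}

\begin{remark}\label{rem:convex}
For $m = n-1$ every integrand which is elliptic in the sense of~\cite[3.16]{FK18} is convex. Indeed, for the integrand frozen at~$x$, a flat disc has no more energy than any Lipschitz graph over it with the same boundary. Finely corrugated graphs give $\phi_x(\nu_1+\nu_2) \le \phi_x(\nu_1) + \phi_x(\nu_2)$ whenever $\nu_i \bullet (\nu_1+\nu_2) > 0$ for $i=1,2$. Hence $\phi_x$ is locally convex away from~$0$, and therefore convex.
\end{remark}

\begin{definition}
A non-empty family $\mathcal C$ of compact subsets of~$\R^n$ is a \emph{deformation class} if $f[S] \in \mathcal C$ whenever $S \in \mathcal C$, $f : \R^n \to \R^n$ is continuous, and $f(x) = x$ for $x \in B$. If this is required only for Lipschitz maps~$f$, we speak of a \emph{Lipschitz deformation class}.
\end{definition}

\begin{remark}\label{rem:classes}
The compact sets $S$ for which a given subgroup of the \v{C}ech or singular homology of~$B$, with any coefficients, vanishes in $S \cup B$ form a deformation class. So do the images of all continuous extensions to a compact manifold of a given map from its boundary to~$B$. David's \emph{sliding class} of a compact set~$S_0$ consists of the sets $\varphi_1[S_0]$, where $\varphi_t : S_0 \to \R^n$ is a homotopy starting at the inclusion, $\varphi_t[S_0 \cap B] \subseteq B$ for $t \in I$, and $\varphi_1$ is Lipschitz. It is a Lipschitz deformation class.

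We use more maps than the admissible deformations of~\cite[3.1]{FK18}. Some enlargement is unavoidable once limits are excluded. The derivative of an admissible deformation is the identity on~$B$, so no such map flattens a hemisphere spanning an $(m-1)$-sphere.
\end{remark}

Here is our main theorem.

\begin{theorem}\label{thm:main}
Let $m = n-1 \ge 3$, $F$ be a bounded convex integrand, and $\mathcal C$ be a deformation class. Assume $\mu = \inf\{ \Phi_F(S \cap U) : S \in \mathcal C \} < \infty$.

Then there exists $S \in \mathcal C$ such that $S \cap U$ is $(\HM^m,m)$~rectifiable and $\Phi_F(S \cap U) = \mu$.
\end{theorem}

The remaining conclusions of~\cite[3.20]{FK18} then hold for the constant sequence. The restriction on the dimensions is necessary.

\begin{theorem}\label{thm:example}
Let $m \ge 2$ and either $n \ge m+2$ or $(m,n) = (2,3)$. There exist a compact neighbourhood retract~$B$ and a deformation class~$\mathcal C$ such that $\inf\{\HM^m(S \cap U) : S \in \mathcal C\}$ is finite and is not attained.
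\end{theorem}

\begin{definition}
Let $m = n-1 \ge 2$. We set $H = H_1(U)$; this group is finitely generated by~\eqref{eq:alex}. For compact~$S$ let $N(S) \subseteq H$ be the image of $H_1(U \without S)$. If $B$ is a closed oriented $(n-2)$~dimensional submanifold, then $\lk : H \to \Z$ denotes the linking number with~$B$.
\end{definition}

\begin{theorem}\label{thm:lip}
Let $m = n-1 \ge 3$ and $\mathcal C$ be a Lipschitz deformation class with $\mu = \inf\{\HM^m(S \cap U) : S \in \mathcal C\} < \infty$. Assume one of the following.
\begin{enumerate}
\item\label{i:free} $\Bdry U$ is a closed hypersurface of class~$\cnt^1$.
\item\label{i:ext} $B$ is a closed $(n-2)$~dimensional submanifold of class~$\cnt^1$ contained in the boundary of a compact convex body.
\item\label{i:wire} $B$ is a closed oriented $(n-2)$~dimensional submanifold of class~$\cnt^\infty$, and $N(S) \subseteq \ker \lk$ for all $S \in \mathcal C$, with equality for some $S$ satisfying $\HM^m(S) < \infty$.
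\end{enumerate}
Then there exists $S \in \mathcal C$ such that $S \cap U$ is $(\HM^m,m)$~rectifiable and $\HM^m(S \cap U) = \mu$.
\end{theorem}

\begin{corollary}\label{cor:sliding}
Let $m = n-1 \ge 3$ and $S_0$ be compact with $\HM^m(S_0 \cap U) < \infty$. The sliding class of~$S_0$ contains a minimiser of $\HM^m(S \cap U)$ if $B$ is as in \ref{thm:lip}\ref{i:free} or~\ref{i:ext}. It also does if $B$ is as in~\ref{thm:lip}\ref{i:wire} and $N(S_0) = \ker\lk$.
\end{corollary}

\begin{proof}
It suffices to show $N(\varphi_1[S_0]) \subseteq N(S_0)$ for $\varphi_t$ as in~\ref{rem:classes}. By~\eqref{eq:alex}, $N(S)$ corresponds to the classes in $\check H^{n-2}(B)$ which extend to $S \cup B$. By Borsuk's homotopy extension theorem, $\varphi_1$ extends to a map $S_0 \cup B \to \varphi_1[S_0] \cup B$ whose restriction to~$B$ is homotopic in~$B$ to the identity. Pulling back by this map gives the inclusion.
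\end{proof}

The condition $N(S_0) = \ker\lk$ holds if $S_0$ is a connected oriented hypersurface with boundary~$B$. It also holds if $B$ is connected and $S_0$ is the image of a ball, or of any compact oriented $m$-manifold, under a Lipschitz map sending the boundary homeomorphically onto~$B$.

\begin{theorem}\label{thm:size}
Let $m = n-1 \ge 2$ and $B$ be a closed oriented $(n-2)$~dimensional submanifold of class~$\cnt^\infty$. Among all integral currents $Z$ with boundary~$B$ there is one of least size $\HM^m(\{x : \boldsymbol\Theta^m(\|Z\|,x) > 0\})$.
\end{theorem}

\begin{remark}\label{rem:open}
We do not settle the sliding problem in full. For a general smooth $B$ of co-dimension two and $N(S_0) \ne \ker\lk$, e.g.\ for non-orientable~$S_0$, we get a minimiser only among continuous deformations. The same is true for integrands other than the area. In~\ref{thm:example} the boundary is not smooth and the class is not generated by one set. Thus, sliding classes with smooth boundary are not decided here when $m = 2$ or $n \ge m+2$.
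\end{remark}

\section{Filling spheres along a tree of cubes}\label{sec:fill}

In this section $3 \le m \le n$. We are given an infinite cubical $(m+1)$-chain in a half-space, whose cells shrink towards a compact set~$\Sigma$. Its boundary consists of a finite chain~$c$ and of cells lying in a set~$R$. In~\ref{thm:fill} we fill $\partial c$ by \emph{maps} of cubes whose images lie in $\Sigma \cup R$ up to an $\HM^m$~null set. A \emph{sphere} will be a copy of $I^{m-1}/\Bdry I^{m-1}$, and $[g]$ denotes the homology class represented by a map~$g$.

\begin{lemma}\label{lem:top}
Let $W$ be an $(m-2)$-connected polyhedron. There exists $C$ such that the following hold.
\begin{enumerate}
\item\label{i:rep} A cellular $(m-1)$-cycle with coefficients bounded by $\theta \ge 1$ is represented by a based map of a sphere with Lipschitz constant at most $C\theta^{1/(m-1)}$.
\item\label{i:holes} Let $I_1,\dots,I_k$ be disjoint cubes in $\Int I^m$. Lipschitz maps $g : \Bdry I^m \to W$ and $g_i : \Bdry I_i \to W$ with $[g] = \sum [g_i]$ have a common Lipschitz extension $I^m \without \bigcup \Int I_i \to W$.
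\item\label{i:null} A Lipschitz map $g : \Bdry I^m \to W$ with $[g] = 0$ has an extension $I^m \to W$ with Lipschitz constant at most $C(1 + \Lip g)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $m \ge 3$, the space $W$ is simply connected and $\pi_{m-1}(W) = H_{m-1}(W)$ by the Hurewicz theorem. For~\ref{i:rep} represent a basis of the group of cycles by based Lipschitz maps, and place at most $C\theta$ copies of them or their reflections on the cells of a grid in~$I^{m-1}$. In~\ref{i:holes} the domain is a connected oriented $m$-manifold, so the only obstruction is $[g] - \sum[g_i]$. Item~\ref{i:null} is a case of~\cite[Theorem~B]{CDMW18}: homotopic $L$-Lipschitz maps from a finite $k$-complex to a finite simply connected complex are $C(1+L)$-Lipschitz homotopic, provided the target is rationally a product of Eilenberg--MacLane spaces through dimension~$k$. Here $k = m-1$.
\end{proof}

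\begin{miniremark}\label{setup}
Let $G$ be a finite direct sum of cyclic groups, $R \subseteq \R^{n+1}$, and $T = \R^n \times \{1\}$. Let $\mathcal A$ be a family of dyadic cubes in~$\R^n$ with sides at most~$1$ and bounded union. Assume that every dyadic cube of side at most~$1$ which contains a member of~$\mathcal A$ belongs to~$\mathcal A$. Put $q^* = q \times [\side q/2, \side q]$. For $q \in \mathcal A$ let $Q_q$ be an $(m+1)$-chain of the grid of side $\side q/2$, with coefficients in~$G$ and support in~$q^*$. The sum $Q = \sum Q_q$ is locally finite in the open upper half-space, and we assume that there $\spt \partial Q \subseteq T \cup R$.

Let $Y$ be the union of the $(m-1)$-skeletons of all dyadic grids in~$\R^{n+1}$ and set
\[
c = (\partial Q) \restrict T \,, \qquad
\Sigma = \bigcap_{k \ge 0} \bigcup \{ q \in \mathcal A : \side q = 2^{-k} \} \,, \qquad
\Xi = (\Sigma \times \{0\}) \cup R \cup Y \,.
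\]
\end{miniremark}

\begin{definition}\label{def:tame}
The data in~\ref{setup} are \emph{tame} if the following hold.
\begin{enumerate}
\item\label{i:sparse} For each $\varepsilon > 0$ there is $l \ge 1$ such that every $q \in \mathcal A$ contains at most $\varepsilon 2^{lm}$ members of~$\mathcal A$ with side $2^{-l}\side q$.
\item\label{i:l2} For each infinite cyclic summand of~$G$, the coefficients of the corresponding component of~$Q_q$ are bounded by numbers $\theta_q$ with $\sup_r r^m \sum_{\side q = r} \theta_q^2 < \infty$.
\item\label{i:lift} For each finite cyclic summand and each unit cube $o \in \mathcal A$, the corresponding components of the chains~$Q_q$ have integer lifts $Q^o_q$, in the same grids and supported in~$q^*$, with uniformly bounded coefficients and with $(9o \times \R) \cap \spt \partial \sum_q Q^o_q \subseteq T \cup R$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:fill}
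In the situation of~\ref{setup} let $L \subseteq R \cap T$ be a finite union of cells of the unit grid. There exist an $(m-2)$-connected polyhedron $W$ containing $L \cup \spt\partial c$, a continuous map $\Psi : W \to \Xi$ which is the identity on~$L$, and a subgroup $D \subseteq H_{m-1}(W)$ such that
\begin{enumerate}
\item\label{i:fillable} if $g : \Bdry I^m \to W$ is Lipschitz and $[g] \in D$, then $\Psi \circ g$ has a continuous extension $I^m \to \Xi$;
\item\label{i:dies} the class of $\partial c$ in $H_{m-1}(W;G) = H_{m-1}(W) \otimes G$ has zero image in $(H_{m-1}(W)/D) \otimes G$.
\end{enumerate}
If the data are tame, then $\Psi$ and the extensions in~\ref{i:fillable} may be taken Lipschitz.
\end{theorem}

\begin{proof}
Until the last step we deal with one summand $\Z/p\Z$ of~$G$, where $p = 0$ or $p \ge 2$. Set
\[
\delta = 4^{-m-2} 17^{-2n} \,, \qquad M = 4 \cdot 21^n/\delta \,, \qquad \varepsilon = (2M)^{-4} \,.
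\]
In the tame case take $l$ from~\ref{def:tame}\ref{i:sparse}; otherwise let $l=1$. Put $\lambda = 2^l$, $r_j = \lambda^{-j}$, and $V_j = \{ v \in \mathcal A : \side v = r_j \}$. We call $j$ the \emph{level} of $v \in V_j$ and write $x_v \in \R^n \times \{0\}$ for the corner of~$v$ with least coordinates. Distinct $v,w \in V_j$ are \emph{neighbours} if $|x_v - x_w|_\infty \le 8r_j$; a cube has fewer than $17^n$ neighbours. Cubes $v \in V_j$ and $v' \in V_{j+1}$ are \emph{near} each other if $|x_v - x_{v'}|_\infty \le 10 r_j$. A prime will always indicate the next level.

\smallskip
\emph{Step 1: sizes.} This step concerns only the tame case. Each $v'$ is near at most $21^n$ cubes~$v$, and each $v$ is near at most $21^n\varepsilon\lambda^m$ cubes~$v'$. If $p > 0$, let $\theta_v \ge 1$ be a constant bounding the coefficients in~\ref{def:tame}\ref{i:lift}. If $p=0$, let
\[
\theta_v = 1 + \max\{ \theta_q : q \in \mathcal A ,\ q \subseteq 21v ,\ r_{j+2} < \side q \le r_j \} \quad \text{for } v \in V_j \,.
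\]
We claim that there are numbers $s_v$ such that for $v \in V_j$
\begin{equation}\label{eq:sizes}
\theta_v^{1/(m-1)} r_j \le s_v \,, \qquad
s_v \le \lambda s_{v'} \ \text{ for $v'$ near $v$} \,, \qquad
\sum_{v' \text{ near } v} s_{v'}^m \le \delta s_v^m \,.
\end{equation}
For $p>0$ take $s_v = \theta_v^{1/(m-1)} r_j$. For $p=0$ we use Rubio de Francia's iteration. On families $\sigma = (\sigma_v)$ with the norm $\sum_j M^j \sum_{v \in V_j} |\sigma_v|$ consider the positive operator
\[
(A\sigma)_v = \lambda^{-m} \sum_{w \in V_{j-1} \text{ near } v} \sigma_w + \delta^{-1} \sum_{v' \in V_{j+1} \text{ near } v} \sigma_{v'} \,.
\]
Its norm is at most $21^n \varepsilon M + 21^n/(\delta M) \le 1/2$. Let $\sigma^0_v = \theta_v^{m/(m-1)} r_j^m$. Since $m/(m-1) \le 3/2$ and $V_j$ has at most $C\varepsilon^j r_j^{-m}$ elements, H\"older's inequality and~\ref{def:tame}\ref{i:l2} give $\sum_{v \in V_j} \sigma^0_v \le C\varepsilon^{j/4}$. Hence $\sigma^0$ has finite norm and $\sigma = \sum_{k \ge 0} A^k\sigma^0$ satisfies $\sigma = \sigma^0 + A\sigma$. We set $s_v = \sigma_v^{1/m}$.

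\smallskip
\emph{Step 2: the tree and its links.} For $v \in V_j$ choose $\rho_v \in [r_j,2r_j)$. In the tame case we require that the sum of $s_{v'}^{m-1}$ over all ordered pairs $(v',w')$ of neighbours with
\begin{equation}\label{eq:cut}
|x_{v'} - x_v|_\infty \le \rho_v < |x_{w'} - x_v|_\infty
\end{equation}
be at most $8 \cdot 17^n \delta s_v^{m-1}$. This bound holds for the mean over~$\rho_v$, because a given pair satisfies~\eqref{eq:cut} for a fraction at most $8/\lambda$ of the radii, and $s_{v'}^{m-1} \le \lambda s_{v'}^m/s_v$ by~\eqref{eq:sizes}.

Order $V_0$ arbitrarily. Once $V_j$ is ordered, let the \emph{parent} of $v' \in V_{j+1}$ be the first $v \in V_j$ with $|x_{v'} - x_v|_\infty \le \rho_v$; the cube of $V_j$ containing~$v'$ is a candidate. Order $V_{j+1}$ so that the parent map is monotone, and let $V_{j+1}$ come after~$V_j$. The words \emph{child} and \emph{ancestor} refer to this map. Parents of neighbours are equal or are neighbours.

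If $p = 0$, no cube is \emph{marked}. If $p>0$, we mark all cubes, except that in the tame case we mark only those which have a neighbour with a different ancestor in~$V_0$. The parent of a marked cube is marked.

A \emph{link} is either a pair $e = (v,w)$ of neighbours with $v < w$, or a symbol $e = (v)$ with $v$ marked. In both cases we write $x_e = x_v$ and $s_e = s_v$. The non-zero incidence numbers are
\[
[v : (v,w)] = 1 \,, \qquad [w : (v,w)] = -1 \,, \qquad [v : (v)] = -p \,.
\]
A link $e'$ is a child of the link obtained by replacing its entries by their parents; a pair whose entries have the same parent is nobody's child. Consequently,
\begin{equation}\label{eq:inc}
\sum_{v' \text{ child of } v} [v':e'] =
\begin{cases} [v:e] & \text{if $e'$ is a child of $e$} \,, \\ 0 & \text{if $e'$ is nobody's child} \,. \end{cases}
\end{equation}
In the tame case we have
\begin{equation}\label{eq:thin}
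\sum_{e' \text{ child of } e} s_{e'}^{m-1} \le 8 \cdot 17^{2n} \delta s_e^{m-1} \,.
\end{equation}
Indeed, each child of $(v,w)$ satisfies~\eqref{eq:cut}. If $(v')$ is a child of~$(v)$, then $v'$ is an entry of a child of one of the fewer than $17^n$ pairs containing~$v$; here $p>0$, so sizes depend only on the level.

\smallskip
\emph{Step 3: cycles.} For $v \in V_j$ let $d_v$ be the sum of integer lifts of the chains $Q_q$ with $q \subseteq v$ and $r_{j+1} < \side q \le r_j$. In the tame case with $p>0$ we use the lifts $Q^o_q$, where $o$ is the ancestor of~$v$ in~$V_0$. Thus $d_v$ is a chain of the grid of side $r_{j+1}$, supported in $K_v = v \times [r_{j+1},r_j]$. Put $O_v = K_v \without \bigcup_{w<v} K_w$ and
\[
y_{vw} = \partial\bigl( (\partial d_w) \restrict O_v \bigr) - \partial\bigl( (\partial d_v) \restrict O_w \bigr) = -y_{wv} \,.
\]
This is a cycle in $K_v \cap K_w$, and for $v<w$ its second term vanishes. If $v<w$ and $K_v$ meets~$K_w$, then either $w$ is a neighbour of~$v$, or the parent of~$w$ is $v$ or a neighbour of~$v$. Since $\partial\partial d_v = 0$, the sum $\sum_w y_{vw}$ is the boundary of $\sum_w (\partial d_w) \restrict O_v$. We split the latter chain, in the grid of side $r_{j+2}$, as
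\[
\sum_w (\partial d_w) \restrict O_v = c_v - t_v + p\, b_v \,,
\]
where $c_v$ is its part in~$T$ and $-t_v$ is its part in $R \without T$. The rest is divisible by~$p$ because $\spt\partial Q \subseteq T \cup R$. We may take $b_v = 0$ unless $v$ is marked. This is clear for $p=0$. If $p>0$ and $v$ is unmarked, then all contributing $w$ have the same ancestor $o \in V_0$ as~$v$, and $v \subseteq 9o$, so~\ref{def:tame}\ref{i:lift} applies.

With $v'$ and $w'$ running over the children of $v$ and~$w$, define
\[
z_v = \sum_{w \in V_{j-1}} y_{vw} - \partial c_v \,, \qquad
y_{(v,w)} = y_{vw} + \sum_{w'} y_{vw'} + \sum_{v'} y_{v'w} \,, \qquad
y_{(v)} = \partial b_v \,.
\]
The middle expression is antisymmetric in $v$ and~$w$. In the next formula the terms $y_{v'w}$ with $w \ne v$ cancel and $-y_{v'v} = y_{vv'}$ remains, so
\begin{equation}\label{eq:balance}
z_v + \sum_e [v:e]\, y_e - \sum_{v'} z_{v'} = \sum_w y_{vw} - \partial c_v - p\,\partial b_v = -\partial t_v \,.
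\end{equation}
In the tame case the coefficients of $z_v$, and of $y_e$ when $[v:e] \ne 0$, are at most $C\theta_v$.

\smallskip
\emph{Step 4: maps of spheres.} For $v \in V_j$ let $Y_v$ be the $(m-1)$-skeleton of $\{ x \in \R^{n+1} : |x - x_v|_\infty \le 9r_j \}$ in the grid of side $r_{j+2}$. Define $Y_v^+$ in the same way with $17r_j$ and~$r_{j+3}$. Write $Y_e = Y_v$ if $x_e = x_v$. These polyhedra are $(m-2)$-connected, $z_v$ is a cycle of~$Y_v$, and $y_e$ is a cycle of~$Y_e$.

Attach abstract spheres to~$Y$ at their base points: for each~$v$ one sphere $\sph{z_v}$ at~$x_v$, and for each link~$e$ two spheres $\sph{y_e}$ and $\sph e$ at~$x_e$. The same symbols denote their homology classes. Let $\Psi$ be the identity on~$Y$. On $\sph{z_v}$ and $\sph{y_e}$ let it be a based map representing $z_v$ in~$Y_v$ and $y_e$ in~$Y_e$ respectively, chosen by~\ref{lem:top}\ref{i:rep} with the least possible~$\theta$.

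For the children $e'$ of~$e$ choose disjoint cubes $I_{e'} \subseteq \Int I^{m-1}$. Let $\beta$ be a based Lipschitz map on~$\sph e$ representing $\sph{y_e} + \sum_{e'} \sph{e'}$. We require that it send $I_{e'}$ onto $\sph{e'}$ by the homothety onto $I^{m-1}$ followed by the quotient map, and the rest of $I^{m-1}$ into $Y_e \cup \sph{y_e}$. Let $\beta$ be the identity on~$Y$ and on the other spheres. We define $\Psi$ on the spheres $\sph e$ by the equation
\[
\Psi = \Psi \circ \beta \,.
\]
To solve it, send the spheres $\sph e$ of level~$i$ to their base points and use the equation for the preceding levels. By induction, a sphere $\sph e$ of level~$j$ is mapped within $|\cdot|_\infty$ distance $20r_j$ of~$x_e$, so these maps converge uniformly as $i \to \infty$. A point lying in nested cubes of all levels is sent to $\Sigma \times \{0\}$, and every other point is sent to~$Y$.

\smallskip
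\emph{Step 5: maps of cubes.} Consider the classes
\[
\zeta_v = \sph{z_v} + \sum_e [v:e] \sph e \,, \qquad
\eta_v = \sph{z_v} + \sum_e [v:e] \sph{y_e} - \sum_{v'} \sph{z_{v'}} \,.
\]
Let $g_v$ and $\bar g_v$ be Lipschitz maps on $\Bdry I^m$ representing them. The map $g_v$ takes values in the union of $Y_v$ with the spheres occurring in~$\zeta_v$, and $\bar g_v$ in the union of $Y_v^+$ with the spheres occurring in~$\eta_v$. Let $W_v$ be the union of $Y_v^+$ with the spheres occurring in $\eta_v$ or in some~$\zeta_{v'}$. By~\eqref{eq:inc},
\[
[\beta \circ g_v] = \eta_v + \sum_{v'} \zeta_{v'} \quad \text{in } H_{m-1}(W_v) \,.
\]
Choose disjoint cubes $I_0$ and $I_{v'}$ in $\Int I^m$. By~\ref{lem:top}\ref{i:holes} there is a Lipschitz map $k_v$ from the complement of their interiors to~$W_v$ with boundary values $\beta \circ g_v$ on $\Bdry I^m$ and, after rescaling, $\bar g_v$ on $\Bdry I_0$ and $g_{v'}$ on $\Bdry I_{v'}$. By~\eqref{eq:balance}, $\Psi \circ \bar g_v$ is null-homologous in the $(m-2)$-connected polyhedron $Y_v^+ \cup \spt t_v \subseteq \Xi$.

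Define $h_v : I^m \to \Xi$ as follows. Outside the small cubes it is $\Psi \circ k_v$. On $I_0$ it is the extension of $\Psi \circ \bar g_v$ given by~\ref{lem:top}\ref{i:null}. On $I_{v'}$ it is the rescaled map~$h_{v'}$. The boundary values match because $\Psi \circ \beta = \Psi$. As before, the recursion is solved by stopping at level~$i$, where we extend by cones in~$\R^{n+1}$, and passing to the uniform limit. Thus $h_v$ is a continuous extension of $\Psi \circ g_v$ with values in~$\Xi$.

\smallskip
\emph{Step 6: Lipschitz bounds.} In the tame case, let the sides of $I_{e'}$ and $I_{v'}$ be $s_{e'}/s_e$ and $s_{v'}/s_v$ rounded up to powers of~$2$, and let $I_0$ have side~$1/4$. By \eqref{eq:sizes} and~\eqref{eq:thin}, in either family the cubes with twice these sides have total volume at most~$1$. They can therefore be placed as non-overlapping dyadic subcubes, and we use their concentric halves. The sides of $I_{e'}$ and $I_{v'}$ are at least $1/\lambda$.

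Translate $x_v$ to the origin and dilate by~$1/r_j$. The requirements on $\beta|_{\sph e}$, $g_v$, $\bar g_v$, and then on~$k_v$, now come from a finite list, since they involve positions, incidence numbers, and small cubes, but not the cycles of Step~3. We use the same map whenever the requirements are the same. The polyhedra $Y_v$ and $Y_v^+ \cup \spt t_v$ also form a finite list. So the constants below do not depend on $v$ or~$e$.

By~\ref{lem:top}\ref{i:rep} and~\eqref{eq:sizes}, the map $\Psi|_{\sph e}$ has local Lipschitz constant at most $Cs_e$ outside the cubes~$I_{e'}$. Rescaling a map with constant $Cs_{e'}$ to $I_{e'}$ gives at most $Cs_e$, with the same~$C$. By induction all the approximating maps, and hence $\Psi|_{\sph e}$, are $Cs_e$-Lipschitz. The entries of every link occurring in $\zeta_{v'}$ are near~$v$, so their sizes are at most~$s_v$. Hence $\Psi$ is $Cs_v$-Lipschitz on each sphere of~$W_v$. Using~\ref{lem:top}\ref{i:null} on~$I_0$, we see that $h_v$ has local Lipschitz constant at most $Cs_v$ outside the cubes~$I_{v'}$. The cone over $\Psi \circ g_v$ obeys a bound of the same form. The same induction gives $\Lip h_v \le Cs_v$.

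\smallskip
\emph{Step 7: conclusion.} Perform the construction for each summand of~$G$. Let $W$ consist of~$L$, the $(m-1)$-skeleton in a fine grid of a large cube, and all spheres $\sph{z_v}$ and $\sph e$ of level~$0$. The cube is to contain~$L$, and its skeleton all $Y_v$ with $v \in V_0$. Let $D$ be generated by the classes $\zeta_v$ and $\sph{z_v} - z_v$ for $v \in V_0$. Each generator has a representative whose composition with~$\Psi$ extends as required, so~\ref{i:fillable} follows from~\ref{lem:top}\ref{i:holes}. The chain $\sum_{v \in V_0} c_v$ is an integer lift of the component of~$c$ in $\Z/p\Z$, and modulo~$D$
\[
\partial \sum_{v \in V_0} c_v = -\sum_{v \in V_0} z_v \equiv \sum_{v \in V_0} \sum_e [v:e] \sph e = -p \sum_{v \in V_0 \text{ marked}} \sph{(v)} \,.
\]
This proves~\ref{i:dies}.
\end{proof}

\section{Minimal partitions}\label{sec:part}

From now until section~\ref{sec:example} we assume $m = n-1 \ge 2$. Here we collect the local properties of minimal partitions. They are essentially known, cf.~\cite{CT91,MT93}; we include short proofs of the versions we need.

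\begin{miniremark}\label{mrem:part}
A \emph{partition} of an open set~$O$ is a measurable function~$u$ on~$O$ with countably many values, whose level sets have locally summable perimeters. Its \emph{jump set} $J_u$ is the union of their essential boundaries in~$O$. It is countably rectifiable. At $\HM^m$ almost every point of~$J_u$ two level sets have density~$\frac12$, and at almost every other point one level set has density~$1$; see~\cite[4.17]{AFP00}. We denote by $E_u$ the support of $\HM^m \restrict J_u$ in~$O$ and normalise $u$ to be locally constant on $O \without E_u$.

Let $u_i$ be partitions of a ball with $\HM^m(J_{u_i})$ bounded. By~\cite[4.19, 4.20]{AFP00} we may pass to a subsequence and rename injectively the values of each~$u_i$ so that $\sum_i \LM^n(\{u_i \ne u\}) < \infty$ for some partition~$u$. Reshetnyak's theorem~\cite[2.38]{AFP00}, applied to each level set, then gives
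\begin{equation}\label{eq:lsc}
\int_{J_u} \chi F \,\mathrm d\HM^m \le \liminf_{i\to\infty} \int_{J_{u_i}} \chi F \,\mathrm d\HM^m
\end{equation}
for convex integrands $F$ and continuous functions $\chi \ge 0$.
\end{miniremark}

\begin{definition}
A partition $u$ of~$O$ is \emph{$\Lambda$-minimal}, where $\Lambda \ge 1$, if $\HM^m(J_u \without J_v) \le \Lambda \HM^m(J_v \without J_u)$ for every partition~$v$ which equals~$u$ outside a compact subset of~$O$. It makes no difference whether $v$ may take new values, since replacing them by an old one can only shrink~$J_v$.
\end{definition}

\begin{lemma}\label{lem:dens}
Let $u$ be $\Lambda$-minimal in $O \supseteq \oball xr$.
\begin{enumerate}
\item\label{i:upper} $\HM^m(J_u \cap K) \le \Lambda \HM^m(\Bdry K)$ for each compact convex body $K \subseteq O$.
\item\label{i:elim} For each $k$ there is $\eta = \eta(n,\Lambda,k) > 0$ with the following property. If $k$ level sets cover $\oball xr$ up to volume $\eta r^n$, then they cover almost all of $\oball x{r/2}$.
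\item\label{i:lower} If $x \in E_u$, then $\HM^m(J_u \cap \oball xr) \ge r^m/C(n,\Lambda)$. Consequently $\HM^m(E_u \without J_u) = 0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For~\ref{i:upper} make $u$ constant on slightly larger convex bodies. For~\ref{i:elim} let $W$ be the complement of the $k$ level sets and $V(\rho) = \LM^n(W \cap \oball x\rho)$. For almost all~$\rho$, adding $W \cap \oball x\rho$ to one of the $k$ sets erases their common boundary in the ball and creates new jumps of measure at most $V'(\rho)$. Summing over the $k$ choices gives $\Per(W \cap \oball x\rho) \le (k\Lambda+1)V'(\rho)$. By the isoperimetric inequality, $(V^{1/n})'$ is bounded from below wherever $V>0$, which proves~\ref{i:elim}. Item~\ref{i:lower} follows from the case $k=1$, the relative isoperimetric inequality, and~\cite[2.10.19]{Fed69}.
\end{proof}

\begin{lemma}\label{lem:cpt}
Let $u_i$ be $\Lambda_i$-minimal in $\oball 01$ and $\Lambda_i \to 1$. A subsequence converges as in~\ref{mrem:part} to a $1$-minimal partition~$u$, and $\HM^m \restrict E_{u_i} \to \HM^m \restrict E_u$ weakly in $\oball 01$.
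\end{lemma}

\begin{proof}
The limit exists by~\ref{lem:dens}\ref{i:upper}. Let $v$ be a competitor for~$u$. For almost all $\rho$ close to~$1$ the traces of $u_i$ and~$v$ on the sphere of radius~$\rho$ differ on sets of measure tending to~$0$. Replacing $u_i$ by $v$ in $\oball 0\rho$ gives
\[
\limsup_{i\to\infty} \HM^m(J_{u_i} \cap \oball 0\rho) \le \HM^m(J_v \cap \oball 0\rho) \,.
\]
With~\eqref{eq:lsc} this shows that $u$ is $1$-minimal and, for $v=u$, that the measures converge.
\end{proof}

If $u$ is $1$-minimal, then $E_u$ carries a stationary varifold of multiplicity one. We may thus use the monotonicity formula, the existence of tangent cones, the convex hull property, and Allard's regularity theorem; see \cite{All72} and~\cite[\S\S17, 19, 24]{Sim83}.

\begin{lemma}\label{lem:finite}
Let $u$ be $\Lambda(r)$-minimal in $\oball xr$ for small~$r$, where $\Lambda(r) \to 1$ as $r \downarrow 0$. Then in some neighbourhood of~$x$ only finitely many level sets have positive volume.
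\end{lemma}

\begin{proof}
Call a point \emph{bad} if the conclusion fails there. By \ref{lem:cpt} and~\ref{lem:dens}\ref{i:elim}, a blow-up limit at a bad point is $1$-minimal and has a bad point at the origin. If the original partition was $1$-minimal, then the jump set of the limit is a cone, so the limit extends to a $1$-minimal partition of~$\R^n$ invariant under dilations. Hence, if $x$ were bad, there would be such a conical partition with infinitely many level sets. Choose one which is invariant under a linear space $V$ of translations of the largest possible dimension. Clearly $V \ne \R^n$. By compactness the unit sphere of $V^\perp$ contains a bad point~$y$. A blow-up limit at~$y$ is invariant under $V + \R y$, a contradiction.
\end{proof}

We call $y \in E_u$ \emph{$\rho$-regular} if $u$ is defined on $\oball y{2\rho}$ and the nearest point projection onto~$E_u$ is single-valued and $2$-Lipschitz on $\oball y\rho$.

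\begin{lemma}\label{lem:reg}
For each $\varepsilon>0$ there is $\tau>0$ such that if $u$ is $1$-minimal in $\oball x{2r}$, then the points of $E_u \cap \cball xr$ which are not $\tau r$-regular have $\HM^m$ measure at most $\varepsilon r^m$.
\end{lemma}

\begin{proof}
Otherwise take counterexamples $u_i$ with $x=0$, $r=1$, $\tau_i \to 0$, and a limit~$u$ as in~\ref{lem:cpt}. At almost every point of~$E_u$ the density is~$1$. By Allard's theorem and elliptic estimates, such a point has a neighbourhood in which the sets $E_{u_i}$, for large~$i$, are graphs with uniform $\cnt^2$ bounds. In a smaller open neighbourhood all their points are then $\tau_i$-regular. Finitely many of these neighbourhoods cover $\cball 01$ up to a compact set of $\HM^m \restrict E_u$ measure less than~$\varepsilon$. This contradicts the convergence of the measures.
\end{proof}

\section{Minimal sections of covering spaces}

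We now produce the minimal set. The point of~\ref{lem:section} is that the covering space may vary along a minimising sequence.

\begin{definition}
Fix a locally finite cover of~$U$ by open balls $O_a \subseteq U$ and a cocycle $h_{ab} \in H$ representing the identity in $\check H^1(U;H) = \operatorname{Hom}(H,H)$. For a subgroup $N \subseteq H$, an \emph{$N$-section} $u$ is a family of partitions $u_a : O_a \to H/N$ with $u_a - u_b = h_{ab} + N$ on $O_a \cap O_b$.

In other words, $u$ is a discontinuous section of the covering space of~$U$ with group $H/N$. Over a simply connected set it has a \emph{local expression}, a function with values in $H/N$ which is unique up to an additive constant. We denote it also by~$u$. The sets $J_u$ and $E_u$ are defined globally.
\end{definition}

\begin{remark}\label{rem:comp}
If $S$ is compact, $\HM^m(S \cap U) < \infty$, and $N(S) \subseteq N$, then the covering is trivial over $U \without S$. A continuous section over this set has level sets with boundaries in~$S$. By~\cite[4.5.11]{Fed69} it is an $N$-section, and $\Phi_F(J_u) \le \Phi_F(S \cap U)$.
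\end{remark}

\begin{lemma}\label{lem:section}
Let $F$ be bounded and convex and $\mathcal N$ be any family of subgroups of~$H$. If the infimum of $\Phi_F(J_u)$ over all $N \in \mathcal N$ and all $N$-sections~$u$ is finite, then it is attained. For a minimiser~$u$ the set $E_u$ is bounded and $\HM^m(E_u \without J_u) = 0$.
\end{lemma}

\begin{proof}
Let $(N_i,u^i)$ be a minimising sequence. Set
\[
\widehat G = \prod_i (H/N_i) \Big/ \bigoplus_i (H/N_i)
\]
and let $N$ be the kernel of the diagonal map $H \to \widehat G$. Each element of~$N$ lies in $N_i$ for large~$i$. Since $N$ is finitely generated, $N \subseteq N_k$ for some~$k$.

Apply~\ref{mrem:part} in each $O_a$ and pass to a diagonal subsequence; we assume this was done before defining~$\widehat G$. Each level set of positive volume of the limit in~$O_a$ is a limit of sets $\{u^i_a = g_i\}$. Give it the value $(g_i)_i \in \widehat G$. The resulting functions satisfy $\hat u_a - \hat u_b = h_{ab}$ almost everywhere on overlaps. The subgroup $H/N$ acts freely on~$\widehat G$, so a choice of coset representatives gives an equivariant map $\widehat G \to H/N$. Composing $\hat u_a$ with it and with $H/N \to H/N_k$ we obtain an $N_k$-section~$u$, and no new jumps arise. By~\eqref{eq:lsc}, with $\chi$ running through a partition of unity, $u$ is a minimiser.

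Its local expressions are $\Lambda$-minimal with $\Lambda = \sup F/\inf F$. The last assertion follows from~\ref{lem:dens}\ref{i:lower}, because $\HM^m(J_u) < \infty$ and $B$ is compact.
\end{proof}

\section{Deforming a competitor onto the minimal set}

In this section we prove~\ref{thm:main}. From a section we build a chain to which~\ref{thm:fill} applies. What remains is an extension problem on a finite complex.

\begin{miniremark}\label{mrem:chain}
Assume $n \ge 4$. Let $S_0$ be compact with $\HM^m(S_0 \cap U) < \infty$ and $G = H/N(S_0)$. Let $E$ be a bounded relatively closed subset of~$U$ with $\HM^m(E) < \infty$, and $u$ be an $N(S_0)$-section which is locally constant on $U \without E$. After a dilation we may assume that a retraction $\varrho$ onto~$B$ is defined on $\{x : \dist(x,B) \le 5\sqrt n\}$. Set
\[
R_B = \{ (x,t) \in \R^n \times I : \dist(x,B) \le 5\sqrt n\, t \} \,.
\]

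In each dyadic cube $q$ with $\side q \le 1$ pick a point $a_q \notin E$. If $3q$ meets~$B$, let $Q_q = 0$. Otherwise use a local expression on~$3q$ to define
\begin{equation}\label{eq:Q}
Q_q = \sum_{q'} \bigl( u(a_{q'}) - u(a_q) \bigr) \, [q^* | q'^*] \,.
\end{equation}
Here $q'$ runs over the $2^n$ dyadic subcubes of~$q$ with half its side and over the $n$ translates of~$q$ by $\side q$ in the positive coordinate directions. The symbol $[q^*|q'^*]$ stands for the common facet, oriented as part of the boundary of~$q^*$. Note that $Q_q = 0$ unless $3q$ meets~$E$.

Let $0 < t \le 1$ and $\dist(x,B) > 4\sqrt n\, t$. All cubes $3q$ with $(x,t) \in q^*$ contain~$x$ and lie in one ball in~$U$. If $t<1$, then near $(x,t)$ the sum of all $Q_q$ equals $-\partial \sum u(a_q) q^*$, so it has no boundary there. If $t=1$, its boundary near $(x,1)$ is, up to a universal sign,
\begin{equation}\label{eq:top}
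\partial \sum_{\side q = 1} u(a_q)\, (q \times \{1\}) \,.
\end{equation}

Let $\mathcal R$ be a family, possibly empty, of dyadic cubes with sides at most~$\frac12$ which contains all dyadic subcubes of its members. We have shown that the hypotheses of~\ref{setup} hold with
\[
\mathcal A = \{ q \notin \mathcal R : 3q \cap E \ne \varnothing \} \,, \qquad
R = R_B \cup \bigcup \{ q^* : q \in \mathcal R ,\ 3q \cap E \ne \varnothing \} \,,
\]
and that $c$ is given by~\eqref{eq:top} wherever $\dist(x,B) > 4\sqrt n$.
\end{miniremark}

\begin{lemma}\label{lem:deform}
In the situation of~\ref{mrem:chain} let $\pi : \R^{n+1} \to \R^n$ be continuous and
\begin{gather*}
\pi(x,0) = x \ \text{ for } x \in \R^n \,, \qquad \pi(x,t) = \varrho(x) \ \text{ for } (x,t) \in R_B \,, \\
\pi[R] \subseteq E \cup B \,, \qquad \HM^m(\pi[Y] \without B) = 0 \,.
\end{gather*}
Then there is a continuous map $f : \R^n \to \R^n$ fixing $B$ pointwise with $\HM^m(f[S_0] \without (E \cup B)) = 0$. If $\pi$ is Lipschitz and the data are tame, then $f$ may be taken Lipschitz.
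\end{lemma}

\begin{proof}
Identify $T$ with~$\R^n$. Let $L$ be the union of the unit dyadic cubes which meet $\{x : \dist(x,B) \le 4\sqrt n\}$. Then $\spt\partial c \subseteq L \subseteq R \cap T$. Take $W$, $\Psi$, $D$ from~\ref{thm:fill}. Put $\Pi = H_{m-1}(W)/D$, and let $\kappa \in H^{m-1}(W;\Pi)$ correspond to the quotient map.

\emph{We claim that $\kappa|_B$ extends to a class in $\check H^{m-1}(S_0 \cup B;\Pi)$.} Under~\eqref{eq:alex} the class $\kappa|_L$ corresponds to some $\sum \gamma_i \otimes \omega_i$. We may take the $\gamma_i$ to be closed polygons through centres of adjacent unit cubes not contained in~$L$. The linking number of $\gamma_i$ with $\partial c$ is its intersection number with~$c$. By~\eqref{eq:top} this is, up to a universal sign, the sum of the differences $u(a_{q'}) - u(a_q)$ along~$\gamma_i$. That sum is, again up to sign, the holonomy of the covering along~$\gamma_i$, i.e., the class $[\gamma_i] \in G$. By~\ref{thm:fill}\ref{i:dies}, $\kappa$ vanishes on~$\partial c$; hence
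\[
\sum [\gamma_i] \otimes \omega_i = 0 \quad \text{in } G \otimes \Pi \,.
\]
The sequence $H_1(U \without S_0) \otimes \Pi \to H \otimes \Pi \to G \otimes \Pi$ is exact, so the claim follows from the naturality of~\eqref{eq:alex}.

For a fine dyadic grid let $L'$ and $K'$ be the unions of the cubes meeting $B$ and $S_0 \cup B$ respectively. By continuity of \v{C}ech cohomology we may choose the grid so that $L' \subseteq L$ and $\kappa|_{L'}$ extends to~$K'$. Let $K$ be the union of $L'$ with the $m$-skeleton of~$K'$. Since $W$ is $(m-2)$-connected, the inclusion $L' \to W$ extends to a Lipschitz map $g$ on the union of $L'$ with the $(m-1)$-skeleton of~$K$.

The cochain $\sigma \mapsto [g|_{\partial\sigma}] + D$ on the $m$-cells of $(K,L')$ represents the coboundary of $\kappa|_{L'}$ in $H^m(K,L';\Pi)$, which is zero. So it is the coboundary of a relative $(m-1)$-cochain. Lift the values of the latter to $H_{m-1}(W) = \pi_{m-1}(W)$ and subtract them from~$g$ inside the corresponding $(m-1)$-cells. After this change $[g|_{\partial\sigma}] \in D$ for each $m$-cell $\sigma$ not in~$L'$. By~\ref{thm:fill}\ref{i:fillable}, $\Psi \circ g$ extends to a map $h : K \to \Xi$.

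Each $n$-cube of $K'$ not in $L'$ has an interior point outside~$S_0$. Central projections from these points give a Lipschitz map $P : S_0 \cup B \to K$ which fixes~$B$. Set $f = \pi \circ h \circ P$ and extend it to~$\R^n$ by the theorem of Tietze or of Kirszbraun. For $x \in B$ we have $f(x) = \pi(x,1) = x$. Since $\Sigma \subseteq \Clos E$, we get $f[S_0] \subseteq \pi[\Xi] \subseteq E \cup B \cup \pi[Y]$.
\end{proof}

\begin{proof}[Proof of~\ref{thm:main}]
Apply~\ref{lem:section} to $\mathcal N = \{ N(S) : S \in \mathcal C ,\ \HM^m(S \cap U) < \infty \}$. By~\ref{rem:comp} we obtain $S_0 \in \mathcal C$ with $\HM^m(S_0 \cap U) < \infty$ and an $N(S_0)$-section~$u$ such that $E = E_u$ is bounded and rectifiable and $\Phi_F(E) \le \mu$. Use~\ref{mrem:chain} with $\mathcal R = \varnothing$. The first two conditions in~\ref{lem:deform} define $\pi$ continuously on a closed set. Whitney's construction extends it to a continuous map which is smooth off that set, and then $\HM^m(\pi[Y] \without B) = 0$. With $f$ from~\ref{lem:deform}, the set $S = f[S_0]$ belongs to~$\mathcal C$, and $S \cap U$ is contained in~$E$ up to a null set.
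\end{proof}

\section{Multiplicity bounds and Lipschitz deformations}

Here we prove \ref{thm:lip} and~\ref{thm:size}. Throughout the section $F \equiv 1$, the set $B$ is as in one of the cases \ref{i:free}, \ref{i:ext}, \ref{i:wire} of~\ref{thm:lip}, $u$ minimises $\HM^m(J_u)$ among $N$-sections, and $E = E_u$. In case~\ref{i:wire} we assume $N = \ker\lk$. In all cases $\varrho$ may be taken Lipschitz. We have to verify the three conditions of~\ref{def:tame}, and we start with the estimate needed in case~\ref{i:wire}. There $H/N = \Z$, and we write $\theta(x)$ for the absolute value of the jump of~$u$ at $x \in J_u$.

\begin{lemma}\label{lem:hardy}
In case~\ref{i:wire} we have $\HM^m(\{ x \in E : \theta(x) = k \}) \le Ck^{-7/2}$ for $k \ge 1$. In particular $\int_E \theta^2 \,\mathrm d\HM^m < \infty$.
\end{lemma}

\begin{proof}
Let $d = \dist(\cdot,B)$. Choose a smooth map $\varphi : U \to \R/\Z$ which induces~$\lk$ and is constant near infinity. It has degree $\pm1$ on the meridians of~$B$. After a homotopy we may thus assume that near~$B$ it is $(2\pi)^{-1}$ times the angular coordinate of a normal framing, so that $|\mathrm D\varphi| \le (2\pi d)^{-1} + C$. Near~$B$ we have $\Delta d \ge 1/d - C$. The divergence theorem for $\operatorname{grad} d$, multiplied by a cut-off function, gives $\int_W d^{-1} \le \Per(W) + C\LM^n(W)$ for bounded sets~$W$ of finite perimeter. Since $2\pi > 6$, the isoperimetric inequality yields
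\begin{equation}\label{eq:hardy}
6 \int_W |\mathrm D\varphi| \,\mathrm d\LM^n \le \Per(W) \quad \text{if $\LM^n(W)$ is small enough} \,.
\end{equation}

Sections correspond to real valued lifts of~$\varphi$. Let $\vartheta$ correspond to~$u$. It is smooth on $U \without E$ and constant near infinity. At almost every point of~$E$ it has traces $\vartheta^- < \vartheta^+ = \vartheta^- + \theta$. Put
\[
b(\gamma) = \HM^m(\{ x \in U \without E : \vartheta(x) = \gamma \}) \,, \qquad
E_{k,\gamma} = \{ x \in E : \theta(x) = k ,\ \vartheta^-(x) < \gamma < \vartheta^+(x) \} \,.
\]
Subtracting $k$ from $\vartheta$ on $\{\vartheta > \gamma\}$ gives another lift. It has no jump on $E_{k,\gamma}$, and its new jumps lie in $\{\vartheta = \gamma\}$. By minimality,
\begin{equation}\label{eq:shift}
\HM^m(E_{k,\gamma}) \le b(\gamma) \,.
\end{equation}

For $\alpha > 0$ let $W_\alpha = \{|\vartheta| > \alpha\}$. By the co-area formula,
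\[
\omega(\alpha) := \int_{W_\alpha} |\mathrm D\varphi| \,\mathrm d\LM^n = \int_\alpha^\infty \bigl( b(\gamma) + b(-\gamma) \bigr) \,\mathrm d\gamma < \infty \,.
\]
For almost all~$\alpha$, up to a null set, the essential boundary of $W_\alpha$ consists of points outside~$E$ with $|\vartheta| = \alpha$ and of points of~$E$ at which exactly one trace lies in $(-\alpha,\alpha)$. A point with $|\vartheta^-| < \alpha < \vartheta^+$ and $\theta = k$ lies in $E_{k,\alpha}$, and also in $E_{k,\gamma}$ whenever $\alpha < \gamma < k - \alpha$. By~\eqref{eq:shift} all such points, for all~$k$, have measure at most
\[
\sum_{1 \le k < 2\alpha+1} b(\alpha) + \sum_{k \ge 2\alpha+1} \int_{k-\alpha-1}^{k-\alpha} b(\gamma) \,\mathrm d\gamma
\le (2\alpha+1) b(\alpha) + \int_\alpha^\infty b(\gamma) \,\mathrm d\gamma \,.
\]
The points with $\vartheta^- < -\alpha$ are treated symmetrically. For large~$\alpha$ the set $W_\alpha$ is bounded and has small volume, so~\eqref{eq:hardy} gives, for almost all large~$\alpha$,
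\[
6\omega(\alpha) \le \Per(W_\alpha) \le -(2\alpha+2)\omega'(\alpha) + \omega(\alpha) \,.
\]
Hence $\omega(\alpha) \le C(1+\alpha)^{-5/2}$. Finally, at least half of any interval of length~$k$ lies outside $(-k/4,k/4)$. Integrating~\eqref{eq:shift} over $|\gamma| > k/4$ we get $\frac k2 \HM^m(\{\theta = k\}) \le \omega(k/4)$.
\end{proof}

\begin{proof}[Proof of~\ref{thm:size}]
For almost all~$\gamma$ the lift of $\varphi$ with values in $[\gamma,\gamma+1)$ has a jump set of finite measure, so a minimal lift $\vartheta$ exists by~\ref{lem:section}. By~\ref{lem:hardy} its truncations have uniformly bounded variation. Thus $\vartheta$ has bounded variation, and its differential is the sum of the form $\mathrm d\varphi$ and of a jump part. The jump part is dual to a rectifiable current~$Z$ carried by~$E$ with multiplicity~$\theta$. The current dual to $\mathrm d\varphi$ has boundary $\pm B$, and $\mathrm d\mathrm d\vartheta = 0$. So, suitably oriented, $Z$ is an integral current with boundary~$B$. Any other such current $Z'$ differs from~$Z$ by the boundary of an integer valued function~$w$ of bounded variation. The jump set of one of the lifts $\vartheta \pm w$ then has measure equal to the size of~$Z'$, which is therefore at least $\HM^m(E)$.
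\end{proof}

\begin{miniremark}\label{mrem:reflect}
In case~\ref{i:free} we treat boundary points by reflection. Near $x \in \Bdry U$ take a side of $\Bdry U$ which belongs to~$U$, and flatten it by a $\cnt^1$~diffeomorphism whose derivative at~$x$ is an isometry. Extend the local expression of~$u$ evenly across the hyperplane. Sections obey no boundary condition, so each half of a competitor for the extension gives a competitor for~$u$. Moreover, the jump set of an even partition meets the hyperplane in a null set. Hence the extension is $\Lambda(r)$-minimal in the ball of radius~$r$ around the image of~$x$, where $\Lambda(r) \to 1$ as $r \downarrow 0$, uniformly in~$x$.
\end{miniremark}

From now on $n \ge 4$. In~\ref{mrem:chain} we let $\mathcal R$ consist of the dyadic cubes $q$ with $\side q \le \frac12$ and $\dist(q,B) > 20\sqrt n\,\side q$ such that the nearest point projection $\xi$ onto $E \cup B$ is single-valued and $2$-Lipschitz on~$3q$.

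\begin{lemma}\label{lem:coeff}
After a sufficiently large dilation, and for a suitable choice of the points~$a_q$, conditions \ref{def:tame}\ref{i:l2} and~\ref{def:tame}\ref{i:lift} hold. In case~\ref{i:ext} we first alter the section, keeping it locally constant off the same set~$E$.
\end{lemma}

\begin{proof}
\emph{Case~\ref{i:free}.} By \ref{lem:finite} and~\ref{mrem:reflect}, we can cover $\Clos E$ by finitely many open sets~$O$ such that $u$ has an expression on $O \cap U$ taking finitely many values off~$E$. After a dilation, $13o$ lies in one of them for each unit cube $o \in \mathcal A$. So the coefficients in~\eqref{eq:Q} form a finite set. Given a summand $\Z/p\Z$ with $p>0$, compose the corresponding component of the expression with the lift $\Z/p\Z \to \{0,\dots,p-1\}$. For $q \subseteq 11o$ define $Q^o_q$ by~\eqref{eq:Q} with this integer valued function in place of~$u$. For other~$q$ lift each coefficient to $\{0,\dots,p-1\}$. The computation in~\ref{mrem:chain} applies over~$9o$ and gives~\ref{def:tame}\ref{i:lift}. Condition \ref{def:tame}\ref{i:l2} follows from the boundedness of the coefficients and from~\ref{def:tame}\ref{i:sparse}, which is proved independently in~\ref{lem:sparse}.

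\emph{Case~\ref{i:ext}.} Let $K$ be the convex body. By the convex hull property $E \subseteq K$. Fix a local expression on $\Int K$. It determines one on every open convex subset of~$U$ which meets~$K$. Near $z \in \Bdry K \without B$ this expression has a constant value $g(z)$ on the exterior of~$K$. The function $g$ is locally constant, and $\Bdry K \without B$ has finitely many components by Alexander duality. So $g$ has a finite set $\mathcal F$ of values. In $\Int K$ replace all values of~$u$ not in~$\mathcal F$ by a fixed element of~$\mathcal F$. The section stays locally constant off~$E$. Its expressions on open convex subsets of~$U$ meeting~$K$ now take values in~$\mathcal F$ off~$E$, and on the other ones they are constant. We conclude as before, lifting all these expressions by the same map $\Z/p\Z \to \{0,\dots,p-1\}$.

\emph{Case~\ref{i:wire}.} Here $G = \Z$. For $q \subseteq U$ choose $a_q$ so that $u(a_q)$ is a median of $u$ on~$q$. If $3q \subseteq U$, then Poincar\'e's inequality on~$3q$ bounds the coefficients in~\eqref{eq:Q} by $\theta_q = C\side q^{-m} \int_{E \cap 3q} \theta \,\mathrm d\HM^m$; otherwise let $\theta_q = 0$. By~\ref{lem:dens}\ref{i:upper} and the Cauchy--Schwarz inequality, $\side q^m \theta_q^2 \le C\int_{E \cap 3q} \theta^2 \,\mathrm d\HM^m$. Now sum over the cubes of a given side and use~\ref{lem:hardy}.
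\end{proof}

\begin{lemma}\label{lem:sparse}
The family $\mathcal A$ satisfies~\ref{def:tame}\ref{i:sparse}.
\end{lemma}

\begin{proof}
Let $v$ be a dyadic cube with side $r \le 1$. We first show that, uniformly in~$v$,
\begin{equation}\label{eq:strip}
r^{-m} \HM^m(\{ x \in E \cap 3v : \dist(x,B) < \tau r \}) \to 0 \quad \text{as } \tau \downarrow 0 \,.
\end{equation}
In cases \ref{i:ext} and~\ref{i:wire}, the part of $3v$ at distance between $2^{-k-1}r$ and $2^{-k}r$ from~$B$ is covered by $C2^{k(m-1)}$ closed balls in~$U$ of radius $2^{-k-3}r$. By~\ref{lem:dens}\ref{i:upper} the left side of~\eqref{eq:strip} is at most~$C\tau$. In case~\ref{i:free} suppose~\eqref{eq:strip} fails along $v_i$ and $\tau_i \to 0$. Since $\HM^m(E) < \infty$, the sides of $v_i$ tend to~$0$. Reflect as in~\ref{mrem:reflect}, rescale, and apply~\ref{lem:cpt}. The limit is an even partition whose jump set has positive measure in the hyperplane, which is impossible.

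The rest of $E \cap 3v$ is covered by $C\tau^{-n}$ balls of radius $\tau r/2$ to which~\ref{lem:reg} applies. Put $\ell = 2^{-l}r$ and let $E'$ be the set of points of $E \cap 3v$ which are not $30\sqrt n\,\ell$-regular. Choosing first $\tau$ and then~$l$, we see that $r^{-m}\HM^m(E') \to 0$ as $l \to \infty$, uniformly in~$v$.

Let $q \in \mathcal A$ satisfy $q \subseteq v$ and $\side q = \ell$, and pick $y \in E \cap 3q$. Since $q \notin \mathcal R$, we have $E \cap \oball y\ell \subseteq E'$. This set has measure at least $\ell^m/C$ if $\dist(y,B) \ge \ell$, by~\ref{lem:dens}\ref{i:lower}. In case~\ref{i:free} the same bound holds for every~$y$ by~\ref{mrem:reflect}. In the other cases at most $C2^{l(m-1)}$ cubes have $\dist(y,B) < \ell$. The balls $\oball y\ell$ have bounded overlap, so the number of cubes~$q$ is at most $C2^{lm}\bigl( r^{-m}\HM^m(E') + 2^{-l} \bigr)$.
\end{proof}

\begin{proof}[Proof of~\ref{thm:lip}]
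In cases \ref{i:free} and~\ref{i:ext} choose $S_0$ and $u$ as in the proof of~\ref{thm:main}. In case~\ref{i:wire} take $S_0 \in \mathcal C$ of finite measure with $N(S_0) = \ker\lk$, and apply~\ref{lem:section} to $\mathcal N = \{\ker\lk\}$. In all cases $\HM^m(E) \le \mu$ by~\ref{rem:comp}. The data of~\ref{mrem:chain} are tame by \ref{lem:coeff} and~\ref{lem:sparse}.

Define $\pi(x,0) = x$, $\pi(x,t) = \varrho(x)$ on~$R_B$, and $\pi(x,t) = \xi(x)$ on the boxes $q^*$ forming the rest of~$R$. Then $|\pi(x,t) - x| \le Ct$. This gives a Lipschitz bound for any two points whose distance is at least half of the larger of their heights. Consider two points which are closer. If one lies in one of the boxes~$q^*$, then the other lies in $3q \times (0,2\side q)$, which misses~$R_B$. So $\pi$ is given at both points by $\xi|_{3q}$, or at both by~$\varrho$. Thus $\pi$ is Lipschitz, and it has a Lipschitz extension to~$\R^{n+1}$. Now~\ref{lem:deform} provides a Lipschitz map~$f$, and $S = f[S_0] \in \mathcal C$ is a minimiser.
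\end{proof}

\section{An example of a class without a minimiser}\label{sec:example}

We prove~\ref{thm:example}. The boundary will be a sphere with a sequence of small lobes. Each lobe can be filled very cheaply, but only by a surface whose topological complexity grows along the sequence. A single competitor can profit from only finitely many of these fillings.

\begin{miniremark}\label{mrem:models}
We identify $\R^m$ with $\R^m \times \{0\} \subseteq \R^n$ and define compact sets $M_j$ which meet $\R^m$ exactly in its unit sphere. If $(m,n) = (2,3)$, let $M_j$ be a smooth connected orientable surface of genus~$j$ bounded by the unit circle. If $n \ge m+2$, let $M_j$ be the image of the closed unit ball of $\mathbf C \times \R^{m-2}$ under the Lipschitz map
\[
(z,y) \mapsto \bigl( z^{j+1}|z|^{-j} ,\ y ,\ (1 - |(z,y)|)(z+2) \bigr) \in \R^m \times \mathbf C \,.
\]
This map is injective in the open ball and has degree $j+1$ on the boundary. Hence $H_{m-1}(M_j) = \Z/(j+1)\Z$, generated by the unit sphere. In both cases $M_j$ is an $(m-2)$-connected neighbourhood retract, and $M_j \without \R^m$ contains closed topological $m$-discs of measure arbitrarily close to $\HM^m(M_j) < \infty$.
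\end{miniremark}

\begin{proof}[Proof of~\ref{thm:example}]
\emph{Positions.} Let $D$ be the closed unit ball of~$\R^m$. Choose distinct unit vectors $v_j \in \R^m$ converging to a vector different from all of them. Choose $\varepsilon_j \in (0,\frac13)$ so that the balls $\cball{v_j}{3\varepsilon_j}$ are disjoint and $3\varepsilon_i \le 1 - v_i \bullet v_j$ for $i \ne j$. Let $\xi_j$ be the nearest point projection onto the convex hull of
\[
\{ x \in \cball 02 : x \bullet v_j \le 1 \} \cup \{ w_j \} \,, \qquad \text{where } w_j = (1+\varepsilon_j)v_j \,.
\]
It is $1$-Lipschitz, and it fixes $D$ and all $\cball{v_i}{3\varepsilon_i}$ with $i \ne j$. It maps some open ball $O_j$, with centre $(1+2\varepsilon_j)v_j$ and radius less than~$\varepsilon_j$, to the point~$w_j$. Shrink $M_j$ and translate it into~$O_j$, so that it meets $\R^m$ in the boundary $\gamma_j$ of an $m$-ball $D_j$ concentric with~$O_j$. Let $I_j$ be the segment from $v_j$ to the nearest point $e_j$ of~$D_j$; it contains~$w_j$.

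\emph{A lower bound.} Put $Z_j = M_j \cup I_j \cup (\R^n \without O_j)$. Define $\phi_j : Z_j \to M_j$ to be the identity on~$M_j$ and the constant $e_j$ elsewhere. It extends to the union of the cubes of a fine grid which meet~$Z_j$, and then over the $(m-1)$-skeleton of the finitely many remaining cubes. By central projections in the cells of dimension at least~$m$, it extends to $\R^n \without \Lambda_j$, where $\Lambda_j$ is a polyhedron of dimension at most $n-m$ disjoint from~$Z_j$. Fix $\rho_j > 0$ with $3\rho_j \le \dist(\Lambda_j,Z_j)$.

For any compact~$S$, the set of $y \in \oball 0{\rho_j}$ such that $S$ meets $\Lambda_j + y$ has volume at most $C_j \HM^m(S')$, where $S' = S \cap (\Lambda_j + \oball 0{\rho_j})$. To see this, project $S'$ along $(n-m)$-planes parallel to the simplices of~$\Lambda_j$. Hence there is $a_j>0$ such that
\begin{equation}\label{eq:costly}
\HM^m\bigl( S \cap (\Lambda_j + \oball 0{\rho_j}) \bigr) \ge a_j
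\quad \text{if $S$ meets $\Lambda_j + y$ for all $y \in \oball 0{\rho_j}$} \,.
\end{equation}

\emph{The boundary.} Take a thin solid cylinder in~$\R^m$ around the segment joining the centres of $D$ and~$D_j$, and let $A_j$ be the closure of its part outside $D \cup D_j$. Let $P_j \subseteq M_j$ consist of a disc as in~\ref{mrem:models} and of an arc joining its rim to a point of $\gamma_j \without A_j$; apart from its ends the arc misses the disc and~$\R^m$. We arrange that $A_j \subseteq \cball{v_j}{3\varepsilon_j}$, that $A_j \subseteq I_j + \oball 0{\rho_j}$, and that
\begin{equation}\label{eq:cheap}
2\HM^m(A_j) + \HM^m(M_j \without P_j) < a_j \,.
\end{equation}
The set $S_0 = D \cup \bigcup_j (A_j \cup D_j)$ is a topological $m$-ball of finite measure. Let $\Gamma$ be its boundary sphere and $B = \Gamma \cup \bigcup_j P_j$. The sets $P_j$ are contractible, are attached at single points, and have diameters tending to~$0$. So $B$ is compact and locally contractible, hence a neighbourhood retract; see~\cite[Theorem~A.7]{Hat02}. Note that $\Lambda_j + \oball 0{\rho_j} \subseteq O_j \without (B \cup A_j)$.

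Let $\Gamma_j$ be the sphere obtained in the same way with $A_j \cup D_j$ omitted. Within $\Gamma \cup A_j$, the sphere $\Gamma$ is homotopic to the sum of $\Gamma_j$ and $\gamma_j$ joined along~$I_j$. As $\phi_j$ is constant on $\Gamma_j \cup I_j$, the map $\phi_j|_\Gamma$ is homotopic to $\gamma_j$ in~$M_j$.

\emph{The class.} Let $\mathcal C$ consist of the compact sets~$S$ for which $[\Gamma] \in H_{m-1}(S \cup B)$ has finite order if $n \ge m+2$, and is zero if $(m,n) = (2,3)$. This is a deformation class containing~$S_0$. Given $S \in \mathcal C$ with $\HM^m(S \without B) < \infty$ we shall find a better competitor.

There is $k \ge 1$ such that $k[\Gamma] = 0$ in the first case, and such that the loop $\Gamma$ is a product of $k$ commutators in $S \cup B$ in the second. Fix $j>k$. Suppose $S$ misses $\Lambda_j + y$ for some $y \in \oball 0{\rho_j}$. Then $\phi_j(\cdot - y)$ maps $S \cup B$ to~$M_j$, and on~$\Gamma$ it is homotopic to~$\gamma_j$. In the first case $k[\gamma_j] = 0$ in $\Z/(j+1)\Z$. In the second we get a map of degree one from a closed surface of genus~$k$ to one of genus~$j$. Both are impossible, so~\eqref{eq:costly} gives $\HM^m(S \cap O_j \without B) \ge a_j$.

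Set $\tilde S = \xi_j[S] \cup \xi_j[A_j] \cup A_j \cup M_j$. The map $\xi_j$ sends $B$ into $B \cup \xi_j[A_j]$, hence $S \cup B \cup A_j$ into $\tilde S \cup B$. It fixes $\Gamma_j$ and collapses~$\gamma_j$, so it carries $[\Gamma] = [\Gamma_j] + [\gamma_j]$ to~$[\Gamma_j]$. Therefore both $[\Gamma_j]$ and $[\gamma_j]$ have finite order in $H_{m-1}(\tilde S \cup B)$ in the first case, and vanish in the second. Thus $\tilde S \in \mathcal C$. Since $\xi_j$ is $1$-Lipschitz and collapses~$O_j$, we conclude from~\eqref{eq:cheap} that
\[
\HM^m(\tilde S \without B) \le \HM^m(S \without B) - a_j + 2\HM^m(A_j) + \HM^m(M_j \without P_j) < \HM^m(S \without B) \,. \qedhere
\]
\end{proof}

\end{document}
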